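\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{setup}[subsubsection]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\ba}{\mathbf{a}}
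\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Dhol}{\mathbf{D}^b_{\mathrm{hol}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title[Eigenvarieties for compactly supported cohomology]{Eigenvarieties for compactly supported rigid and $\mathscr{D}$-module cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an overconvergent $F$-isocrystal on a smooth quasi-projective variety $Y$ over a finite field. We prove that the compactly supported cohomology of the Schur functors of $E$ attached to the breaks of its Newton polygon varies $p$-adic analytically with the highest weight. This holds in each degree separately, in a range of slopes growing linearly with the weight. The cohomology may be taken on any quasi-projective variety over $Y$, and twisted by any overholonomic $F$-complex. We deduce a cohomological factorisation of the limit $L$-functions of Dwork and Wan, a Riemann hypothesis for the factors in the projective case, and a periodicity theorem of Gouv\^ea--Mazur type for each cohomology group.
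\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Berthelot gave two constructions of $p$-adic cohomology in characteristic $p$. Rigid cohomology is analytic, and so is well suited to Dwork's spectral methods. Arithmetic $\sD$-modules have the six operations and good finiteness properties. Abe and Lazda \cite{AL22} proved that the two theories give the same cohomology with compact support, also on singular varieties. Lazda \cite{Laz23} then identified the two categories of coefficients, and Qin \cite{Qin26} has recently described both in terms of a single stack.

These results concern one coefficient object at a time. One of Dwork's discoveries, however, was that $p$-adic cohomology can vary continuously along a sequence of coefficients whose ranks tend to infinity. His example was the sequence of symmetric powers of the Legendre family \cite{Dwo71}, which later became part of Coleman's theory of finite slope families of modular forms \cite{Col97}. Wan's proof of Dwork's conjecture \cite{Wan99,Wan00} showed that the phenomenon is quite general at the level of $L$-functions: if $E$ has a unit root part of rank one, then the $L$-functions of $\Sym^nE$ converge to a meromorphic function as $n$ tends to infinity and to a $p$-adic limit. Grosse-Kl\"onne \cite{GK03} proved meromorphy in the weight variable as well.

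An $L$-function records only an alternating sum of cohomology groups. It does not say whether the groups themselves move in families, nor whether a family of zeros stays in one degree or keeps its archimedean weight. For Shimura varieties, interpolation in each degree is provided by the theory of eigenvarieties; see \cite{AIP15,Han17,BP21}, and \cite{AI21} for de Rham cohomology. There are also results for special families of exponential sums, such as \cite{Hae17}. We know of none for general varieties and coefficients, and the purpose of this article is to supply them.

Let $Y$ be a smooth quasi-projective variety over a finite field. Our coefficients are systems $(V_\bn)_{\bn\in\N^m}$ of overconvergent $F$-isocrystals on $Y$, which we call \emph{weight systems}. The simplest is $V_n=\Sym^nE$, where at each point the slopes of $E$ are non-negative and at most one of them is zero. An arbitrary $E$ on a connected $Y$ also gives a weight system. If its generic Newton polygon breaks at $a_1,\ldots,a_m$, then $V_\bn$ is the Schur functor of $E$ with $n_j$ columns of length $a_j$, twisted so that its least generic slope is zero. We regard $\N^m$ as a subset of a weight space $\cW$, which is a finite union of $m$-dimensional polydiscs.

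Now let $X\to Y$ be any morphism from a quasi-projective variety, and $\cM$ any overholonomic $F$-complex on $X$. For example $\cM$ may be an isocrystal, giving compactly supported rigid cohomology by \cite{AL22}, or an intersection complex. A subscript $\leq s$ denotes the part of slope at most $s$.

\begin{theoremu}[\ref{theo: main}]
There are constants $c>0$ and $b$ with the following property. For every $s$, every point of $\cW$ has an affinoid neighbourhood $\Sp R$ carrying a perfect complex $C$ with a Frobenius endomorphism, such that
\[ \HH^i(C\otimes_RK(\bn))\cong \HH^i_c(X,\cM\otimes V_\bn)_{\leq s} \]
for all $i$ and all $\bn\in\N^m\cap\Sp R$ with $s<c\min\bn-b$. The modules $\HH^i(C)$ glue to coherent sheaves $\sH^i$ on $\cW\times\A^1$, supported on a Fredholm hypersurface.
\end{theoremu}

We call the supports of the $\sH^i$ the eigenvarieties of $\cM$. Their characteristic series give the limit $L$-function a factorisation like the one in the Weil conjectures.

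\begin{theoremu}[\ref{theo: L}, \ref{theo: weights}, \ref{theo: vanishing}]
There are Fredholm series $P_i$ on $\cW\times\A^1$, attached to the $\sH^i$, such that
\[ \lim_{\bn\to\kappa,\ \min\bn\to\infty}L(X,\cM\otimes V_\bn,T)=\prod_iP_i(\kappa,T)^{(-1)^{i+1}}. \]
Suppose in addition that $X$ is projective.
\begin{enumerate}
\item If $\cM$ is mixed and the weight system is built from pure isocrystals, then each irreducible factor $G$ of $P_i$ has a weight $\omega$. That is, for all $\bn$, the reciprocal zeros of $G(\bn,T)$ of slope less than $c\min\bn-b$ have weight $\omega+\mathrm{wt}(V_\bn)$.
\item If $\cM$ is a single holonomic module and the ordinary locus of $X$ is affine, then $P_i=1$ for $i\neq0$.
\end{enumerate}
\end{theoremu}

The next consequence involves only classical objects. It is a qualitative form of the Gouv\^ea--Mazur conjecture \cite{GM92}, for each cohomology group separately. We state it here for symmetric powers.

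\begin{theoremu}[\ref{theo: periodic}]
Fix $i$ and $s$. The dimension of $\HH^i_c(X,\cM\otimes\Sym^nE)_{\leq s}$, its slopes, and the sizes of the Jordan blocks of Frobenius on it are eventually periodic functions of $n$. On each residue class modulo the period, the characteristic polynomial of Frobenius is eventually an analytic function of $n$.
\end{theoremu}

The difficulty is that these statements cannot be proved by cutting $X$ into smooth affine pieces, as one does for $L$-functions, because they depend on the ranks of the connecting maps. We therefore do not cut $X$ at all. We use the six operations to move $\cM$ to an affine space, where it becomes a finite complex of projective modules over a single ring $D$ of differential operators. Its cohomology then makes sense with coefficients in \emph{any} $D$-module. For these coefficients we take analytic functions of weight $\kappa$ near the unit root line in the projective bundle of $E$. They form a $D$-module which need not be coherent, but on which the inverse of Frobenius acts compactly, even after composition with an element of $D$.

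Several ingredients come from elsewhere. The coefficients are versions of the limit modules of \cite{Wan00,GK03} and of the sheaves of \cite{AIP15,AI21}. We generate a $D$-module from a single map $N\to\sigma^*N$, as Lyubeznik does in characteristic $p$ \cite{Lyu97}. The reduction to finite \'etale covers of affine space goes back to Kedlaya, and the gluing follows \cite{Buz07,Han17}.

We should also say what is not proved. The weight system, unlike $\cM$, must be pulled back from a smooth variety. The constant $c$ is not optimal, and we obtain nothing about slopes outside the stated range. In particular, our results do not decide whether the Betti numbers of $\HH^*_c(X,\cM)$ agree with their $\ell$-adic counterparts.

The article is organised as follows. In \S\ref{sec: prelim} we state the results that we quote. In \S\ref{sec: roots} we prove finiteness and comparison statements for the cohomology of a $D$-module with coefficients of infinite rank. In \S\ref{sec: weights} we construct the coefficients attached to a weight system. The main theorem is proved in \S\ref{sec: main}, and its consequences in \S\ref{sec: appl}.

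\subsection*{Notation and conventions}
\begin{itemize}
\item $k$ is a finite field with $q$ elements and characteristic $p$. Varieties are quasi-projective over $k$.
\item $K$ is a finite extension of $\Q_p$ with residue field $k$, ring of integers $\cV$ and uniformiser $\varpi$. We normalise $|p|=p^{-1}$ and $v(q)=1$.
\item Frobenius means the $q$-power Frobenius, and Frobenius structures $\Phi\colon F^*E\to E$ are $K$-linear. The slope of an eigenvalue $\alpha$ is $v(\alpha)$. The slopes of $E$ at a closed point $y$ are those of $\Phi^{\deg y}$ on the fibre $E_y$, divided by $\deg y$. Bounds $s$ on slopes are rational numbers.
\item We write $\min\bn=\min_jn_j$ for $\bn\in\N^m$. We use multi-index notation, with $\partial^{[\beta]}=\partial^\beta/\beta!$. Radii $\rho>1$ lie in $\sqrt{|K^\times|}$.
\item A Fredholm series over an affinoid algebra is an entire power series in $T$ with constant term $1$. Its zero locus is a Fredholm hypersurface.
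\end{itemize}

\section{Preliminaries}\label{sec: prelim}

\subsection{Overholonomic complexes}\label{sec: hol}

Let $\Dhol(X)$ be the category of overholonomic complexes on a variety $X$. An \emph{$F$-complex} is an object $\cM$ with an isomorphism $F^*\cM\cong\cM$. We set $\HH^i_c(X,\cM)=\HH^i(f_!\cM)$, where $f$ is the structure map. We use the following standard facts, due mainly to Berthelot, Caro, Caro--Tsuzuki and Abe; see \cite[\S1]{AC18} and \cite[\S1]{Abe18}.
\begin{enumerate}
\item There are functors $f^+,f_+,f^!,f_!,\otimes,\mathbf{D}$ compatible with Frobenius. They satisfy the usual adjunctions, base change, the projection formula and localisation.
\item An overconvergent $F$-isocrystal $E$ defines an $F$-complex, again written $E$, compatibly with $f^+$, $\otimes$ and finite \'etale direct image. The functor $-\otimes E$ is exact for the holonomic t-structure and commutes with $f^!$. If $X$ is smooth of dimension $d$, then $E[d]$ is the $\sD^\dagger$-module associated with $E$, and $\mathbf{D}E\cong E^\vee(d)[2d]$.
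\item For each $F$-complex $\cM$ there is a finite partition of $X$ into smooth affine subvarieties, on each of which the restriction of $\cM$ is an iterated extension of shifts of overconvergent $F$-isocrystals.
\item If $X$ is affine and $\cM$ lies in the heart of the holonomic t-structure, then $\HH^i_c(X,\cM)=0$ for $i<0$, and $\HH^i(X,\cM)=0$ for $i>0$.
\item For an overconvergent $F$-isocrystal, $\HH^i_c(X,E)\cong\HH^i_{c,\mathrm{rig}}(X,E)$. For smooth affine $X$, including the compatibility with Frobenius, see \cite{Abe14}. The general case is the main theorem of \cite{AL22}.
\end{enumerate}
On $\HH^i_c$ we always use the Frobenius action given by the $\sD$-module formalism. Only the smooth affine case of (5) enters the proofs.

\subsection{Slopes}\label{sec: slopes}

Let $E$ be a convergent $F$-isocrystal on a smooth variety. We need three theorems of Grothendieck, Katz and Crew, for which see \cite[\S\S3--4]{Ked22}.
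\begin{enumerate}
\item The Newton polygon is constructible, and rises under specialisation.
\item If the Newton polygons at all points have a common vertex, then $E$ has a convergent sub-$F$-isocrystal whose slopes are those to the left of the vertex.
\item Unit root $F$-isocrystals correspond to continuous representations of the \'etale fundamental group, compatibly with lattices and their reductions.
\end{enumerate}

\begin{lemma}\label{lemma: slope}
Let $\cM$ be an $F$-complex on a variety $Z$. There is a constant $b$ such that, if $V$ is an overconvergent $F$-isocrystal with slopes $\geq a$ at all closed points of $Z$, then $\HH^*_c(Z,\cM\otimes V)$ has slopes $\geq a-b$.
\end{lemma}

\begin{proof}
By \S\ref{sec: hol}(3) we may assume that $Z$ is smooth and affine and that $\cM$ is an isocrystal. Let $-b$ be a lower bound for the slopes of $\cM$. By \cite[Theorem 5.4.1]{Ked06}, a lower bound for the slopes of an overconvergent $F$-isocrystal at closed points is also a lower bound for the slopes of its compactly supported rigid cohomology.
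\end{proof}

\subsection{Differential operators on affine space}\label{sec: weyl}

Let $x=(x_1,\ldots,x_d)$, $A_\rho=K\langle x/\rho\rangle$ and $A=\bigcup_{\rho>1}A_\rho$. For $\rho>1>\eta$, let $D_{\rho,\eta}$ be the completion of the Weyl algebra $K[x,\partial]$ for the submultiplicative norm
\[ \Big\|\sum_\beta a_\beta\partial^{[\beta]}\Big\|=\max_\beta|a_\beta|_\rho\,\eta^{-|\beta|}. \]
The union $D$ of these algebras is the ring of global sections of $\sD^\dagger_{\widehat{\mathbb{P}}^d}({}^\dagger\infty)_\Q$.

By theorems of Huyghe \cite{Huy98,NH07}, the global sections functor identifies the bounded derived category of coherent modules over this sheaf with the category of perfect complexes of $D$-modules. Thus $\Dhol(\A^d)$ is a full subcategory of the latter. For an isocrystal $E$, the object $E[d]$ corresponds to the finite projective $A$-module of sections of $E$, and $-\otimes E$ corresponds to $E\otimes_A-$.

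Let $\sigma$ be the lift of Frobenius given by $\sigma(x_i)=x_i^q$. Then $F^*$ corresponds to the functor
\[ \sigma^*N=A\otimes_{\sigma,A}N=\bigoplus_{0\leq\alpha_i<q}x^\alpha\otimes N. \]
By Frobenius descent \cite[\S4.2]{Ber00}, this is an auto-equivalence of the category of coherent $D$-modules. Hence $\sigma^*D$ is an invertible bimodule, and $\sigma^*=\sigma^*D\otimes_D-$ is an auto-equivalence of the category of all $D$-modules.

All our $D$-modules will be obtained from connections by continuity, in the following sense.

\begin{definition}
A \emph{continuous $D$-module} is a sequence $N_0\to N_1\to\cdots$ of Banach spaces and bounded maps, with compatible actions of $K[x,\partial]$ by bounded operators, satisfying the following condition. For each $(\rho,\eta)$ and all large $l$, the action extends to a Banach $D_{\rho,\eta}$-module structure on $N_l$.
\end{definition}

The colimit $N_\infty$ is then a $D$-module. By density, a map of such colimits is $D$-linear as soon as it is induced by bounded $K[x,\partial]$-linear maps between the terms.

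For any module with connection $N$, the Taylor series on $\sigma^{l*}N$ is given by
\begin{equation}\label{eqn: taylor}
\sum_\beta\partial^{[\beta]}(a\otimes n)\,\xi^\beta=a(x+\xi)\sum_\gamma\big((x+\xi)^{q^l}-x^{q^l}\big)^\gamma\otimes\partial^{[\gamma]}n.
\end{equation}
The case $l=1$ shows that $\sigma^*$ preserves continuous $D$-modules. By the Leibniz rule, so does $E\otimes_A-$ for an overconvergent isocrystal $E$. When $N_\infty=D$, the resulting structures are the usual ones on $\sigma^*D$ and $E\otimes_AD$. In general, each element of $N_\infty$ defines a map $D\to N_\infty$ induced by bounded maps. It follows that the continuous structures agree with those on $\sigma^*D\otimes_DN_\infty$ and $(E\otimes_AD)\otimes_DN_\infty$.

\subsection{Slope decompositions}\label{sec: riesz}

We recall Riesz theory in families from \cite[\S A4]{Col97}, \cite[\S\S3--4]{Buz07} and \cite[\S\S2.3, 4.1]{Han17}. Let $R_0=K\langle z_1,\ldots,z_m\rangle$. Suppose we are given finitely many compact operators $U$ on modules of the form $N^0\widehat{\otimes}_KR_0$, with $N^0$ a Banach space. Let $\Delta$ be the product of their Fredholm determinants.

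Let $\Omega=\Sp R\subset\Sp R_0$ be a connected affinoid subdomain. The pair $(\Omega,s)$ is \emph{adapted} if, over $R$, we have $\Delta=\Delta_{\leq s}\Delta_{>s}$ where:
\begin{itemize}
\item $\Delta_{\leq s}$ is a polynomial with constant term $1$ and invertible leading coefficient;
\item at each point of $\Omega$, the reciprocal zeros of the two factors have slopes $\leq s$ and $>s$ respectively.
\end{itemize}
For given $s$, every small enough connected affinoid neighbourhood of a given point is adapted. The parts of $\{\Delta=0\}$ lying in $\Omega\times\{|T|\leq|q|^{-s}\}$, for adapted pairs, form an admissible cover of this hypersurface.

Let $(\Omega,s)$ be adapted, and let $\chi$ be the monic polynomial reciprocal to $\Delta_{\leq s}$. Over $R$, each of the given modules is the direct sum of two closed $U$-stable submodules. The first is finite projective and killed by $\chi(U)$, and $\chi(U)$ is invertible on the second. This decomposition commutes with shrinking $\Omega$, and specialises at each point to the decomposition into slopes $\leq s$ and $>s$.

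\section{Roots and their cohomology}\label{sec: roots}

In this section $R$ is an affinoid algebra over $K$.

\subsection{The $D$-module generated by a root}

For an $A_\rho$-module $N$ we write $\sigma^*N=A_{\rho^{1/q}}\otimes_{\sigma,A_\rho}N$.

\begin{definition}
A \emph{root} over $R$ is a Banach module $N=N^0\widehat{\otimes}_KR$ equipped with the following $R$-linear structures:
\begin{enumerate}
\item a bounded action of $A_\rho$, for some $\rho>1$;
\item an integrable connection for which the $\partial_i$ are bounded;
\item a compact, horizontal, $A_\rho$-linear map $\tau\colon N\to\sigma^*N$.
\end{enumerate}
A morphism of roots is a bounded $R$-linear map respecting these structures.
\end{definition}

No convergence condition is imposed on the connection. Put $N_l=\sigma^{l*}N$. This is a direct sum of $q^{ld}$ copies of $N$, and we give it the maximum norm. Let $N_\infty$ be the colimit of the $N_l$ along the maps $\tau_l=\sigma^{l*}\tau$.

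\begin{example}\label{exa: isoc}
Let $E$ be an overconvergent $F$-isocrystal on $\A^d$. For $\rho$ near $1$, its sections over $A_\rho$ form a root $N$ over $K$, with $\tau$ given by restriction followed by $\Phi^{-1}$. Here $N_\infty$ is the module of sections of $E$ over $A$.
\end{example}

\begin{lemma}\label{lemma: dwork}
For any root $N$, the sequence $(N_l)$ is a continuous $D$-module. The identities $N_{l+1}=\sigma^*N_l$ induce a $D$-linear isomorphism $\tau_\infty\colon N_\infty\to\sigma^*N_\infty$.
\end{lemma}

\begin{proof}
This is Dwork's trick. As the $\partial_i$ are bounded, there is a constant $C_0$ with $\|\partial^{[\gamma]}\|\leq C_0^{|\gamma|}$ on $N$. Fix $\eta<1$. On the polydisc $|x|\leq\rho^{1/q^l}$, $|\xi|\leq\eta$ we have
\[ \big|(x_i+\xi_i)^{q^l}-x_i^{q^l}\big|\leq\rho\max_{j\geq1}\Big|\binom{q^l}{j}\Big|\eta^j\leq\rho\,|q|^l\max_{j\geq1}j\eta^j. \]
For large $l$ this is less than $C_0^{-1}$. Then \eqref{eqn: taylor} shows that $\|\partial^{[\beta]}\|\eta^{|\beta|}$ is bounded on $N_l$. If also $\rho^{1/q^l}\leq\rho'$, it follows that $D_{\rho',\eta}$ acts on $N_l$. The last claim follows from \S\ref{sec: weyl}.
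\end{proof}

\subsection{Finiteness}\label{sec: finite}

Fix an $F$-complex on $\A^d$. Represent it by a bounded complex $\cP$ of finite projective $D$-modules, and represent its Frobenius structure by a chain map $\Phi_\cP\colon\sigma^*\cP\to\cP$. For a root $N$ set
\[ C(N)=\Hom_D(\cP,N_\infty). \]
Since $\sigma^*$ is an equivalence, there is a unique chain endomorphism $U$ of $C(N)$ with
\[ \sigma^*(Uf)=\tau_\infty\circ f\circ\Phi_\cP. \]
It is $R$-linear and natural in $N$. In Example \ref{exa: isoc}, it induces the inverse of the usual Frobenius action on the Ext groups $\HH^i(C(N))$.

We now make $U$ explicit. Let $\psi\colon N_{l+1}=\bigoplus x^\alpha\otimes N_l\to N_l$ be the projection to the summand $\alpha=0$. These maps induce an endomorphism $\psi$ of $N_\infty$. Write a term of $\cP$ as $D^r\epsilon$, with $\epsilon$ an idempotent matrix, and let $p_1,\ldots,p_r$ be the corresponding generators. The matching term of $C(N)$ is $\epsilon N_\infty^r$. If $\Phi_\cP(1\otimes p_j)=\sum_iQ_{ji}p_i$, then
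\[ (Uf)(p_j)=\psi\Big(\sum_iQ_{ji}f(p_i)\Big). \]
Replace the matrix $Q\in M_r(D)$ by $Q\epsilon$. The operator $\psi Q$ on $N_\infty^r$ is then $U$ on $\epsilon N^r_\infty$, and zero on $(1-\epsilon)N^r_\infty$.

By Lemma \ref{lemma: dwork}, we can choose $l\geq1$ so that each of the finitely many matrices $Q$ acts boundedly on $N_l^r$ and on all later terms. Then $\psi Q$ is induced by the operators
\[ U_l\colon N_l^r\xrightarrow{\ Q\ }N_l^r\xrightarrow{\ \psi\ }N_{l-1}^r\xrightarrow{\ \tau_{l-1}\ }N_l^r, \]
which are compact because $\tau$ is.

\begin{proposition}\label{prop: finite}
Let $N$ be a root over $R_0$, and let $(\Sp R,s)$ be adapted to the operators $U_l$. Then there is a decomposition
\[ C(N_R)=C(N_R)_{\leq s}\oplus C(N_R)_{>s} \]
of complexes of $R[U]$-modules. The first summand consists of finite projective $R$-modules killed by $\chi(U)$, and $\chi(U)$ is invertible on the second. The formation of the first summand commutes with shrinking $\Sp R$ and with specialisation to points.
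\end{proposition}

\begin{proof}
Since $\psi\tau_l=\tau_{l-1}\psi$, the two composites of $\tau_l\colon N_l^r\to N_{l+1}^r$ and $\psi Q\colon N_{l+1}^r\to N_l^r$ are $U_l$ and $U_{l+1}$. Hence these operators have the same Fredholm determinant. They are invertible on the summands of slope $\leq s$, so $\tau_l$ is an isomorphism between these summands.

Passing to the colimit, we get a decomposition of the required kind for $N_\infty^r$. The summand of slope $\leq s$ lies in $\epsilon N_\infty^r$, because $\chi(0)$ is a unit. We thus get a decomposition of each term of $C(N_R)$ into the kernel and the image of $\chi(U)$, and the differentials respect it. The last claim holds for $N_l^r$ by \S\ref{sec: riesz}.
\end{proof}

\subsection{A comparison criterion}

For $\kappa\in\Sp R_0(K)$ let $N_\kappa$ be the specialisation of a root $N=N^0\widehat\otimes R_0$. We give it the norm of $N^0$, which does not depend on $\kappa$.

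\begin{proposition}\label{prop: control}
Let $N$ be a root over $R_0$. There is a constant $C_1$, depending only on $N$ and $(\cP,\Phi_\cP)$, with the following property. Let $\kappa\in\Sp R_0(K)$, and let $N'\to N_\kappa$ be an injective morphism of roots over $K$. Suppose that for each $n\in N_\kappa$ there is an $n'\in N'$ with
\[ \|\tau(n-n')\|\leq\theta\|n\|. \]
If $C_1\theta<|q|^s$, then $C(N')_{\leq s}\to C(N_\kappa)_{\leq s}$ is an isomorphism.
\end{proposition}

\begin{proof}
Choose $l$ as in \S\ref{sec: finite}, for the root $N$. Let $C_1$ bound the norms of the maps $\psi Q\colon N_l^r\to N_{l-1}^r$ and of all their specialisations. Fix one term of $\cP$.

The map $N'_\infty\to N_{\kappa,\infty}$ is injective, so we need only prove surjectivity. Choose $l'\geq l$ so that $Q$ also acts boundedly on $(N'_{l'})^r$. Let $\overline{M}$ be the quotient of $N_{\kappa,l'}^r$ by the closure of $(N'_{l'})^r$. It is a Banach space on which $U_{l'}$ acts. Write $\bar n$ for the image in $\overline{M}$ of an element $n\in N_{\kappa,l}^r$.

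The map $\tau_{l-1}$ is a direct sum of copies of $\tau$. Applying the hypothesis to the components of $\psi Qn$, we find $n_1\in N_{\kappa,l}^r$ with
\[ U_{l'}\bar n=\bar n_1,\qquad\|n_1\|\leq C_1\theta\|n\|. \]
Iterating gives $\|U_{l'}^j\bar n\|=O((C_1\theta)^j)$. On the other hand, a non-zero vector $y$ in a finite-dimensional stable subspace of slope $\leq s$ satisfies $\lim_j\|U_{l'}^jy\|^{1/j}\geq|q|^s$. Every element of $(N_{\kappa,l'}^r)_{\leq s}$ comes from $N^r_{\kappa,l}$. We conclude that this subspace lies in the closure of $(N'_{l'})^r$.

The projector onto the part of slope $\leq s$ is continuous. It maps $(N'_{l'})^r$ onto $(N'_{l'})^r_{\leq s}$, which is finite-dimensional and hence closed. So the two parts of slope $\leq s$ coincide.
\end{proof}

\subsection{Finite \'etale covers}\label{sec: cover}

Let $\pi\colon Y\to\A^d$ be finite \'etale. It lifts uniquely to a finite \'etale $A$-algebra $B=\bigcup B_\rho$. The lift $\sigma$ extends uniquely to $B$, and $A\otimes_{\sigma,A}B\cong B$. Thus $\sigma^*$ has the same meaning for $A$-modules and for $B$-modules.

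A \emph{$B$-root} is a root whose $A_\rho$-action is extended to a bounded $B_\rho$-action, compatibly with the connection and with $\tau$. An overconvergent $F$-isocrystal on $Y$ defines a $B$-root as in Example \ref{exa: isoc}. For any $B$-root, the multiplication $\mu\colon B\otimes_AN_\infty\to N_\infty$ is $D$-linear by \S\ref{sec: weyl}, and it commutes with Frobenius.

\begin{proposition}\label{prop: idem}
Let $\cM$ be an $F$-complex on $Y$, and let $\cP$ represent $\pi_+\cM$. There is a chain endomorphism $e$ of $C(N)$, natural in the $B$-root $N$ and in $R$, such that:
\begin{enumerate}
\item up to $R$-linear homotopy, $e^2=e$ and $eU=Ue$;
\item if $N$ is the root of an overconvergent $F$-isocrystal $E$ on $Y$, then $\pi_+$ induces an isomorphism
\[ \Hom_{\Dhol(Y)}(\cM,E[d+i])\cong e\,\HH^i(C(N)), \]
under which $U$ corresponds to the inverse of Frobenius.
\end{enumerate}
\end{proposition}

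\begin{proof}
This is the usual argument with a separability idempotent. The diagonal is open and closed in $Y\times_{\A^d}Y$. By base change, the counit $\varepsilon\colon\pi^+\pi_+\to\mathrm{id}$ therefore has a natural section $\delta_0$, compatible with Frobenius. By the projection formula, the monad $\pi_+\pi^+$ is $B\otimes_A-$. Represent $\pi_+\delta_0$ by a chain map $\delta\colon\cP\to B\otimes_A\cP$, and put
\[ e(f)=\mu\circ(1\otimes f)\circ\delta. \]
This commutes with $U$ up to homotopy, since $\mu$ commutes with Frobenius and $\delta$ does so up to homotopy.

Let $\mu_B$ be the multiplication of $B$. By associativity,
\[ e^2(f)=\mu\circ(1\otimes f)\circ(\mu_B\otimes1)\circ(1\otimes\delta)\circ\delta. \]
The composite of the last three maps represents $\pi_+$ of
\[ \varepsilon\circ\pi^+\pi_+(\delta_0)\circ\delta_0=\delta_0\circ\varepsilon\circ\delta_0=\delta_0. \]
It is therefore homotopic to $\delta$, which proves (1).

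In (2), the map $\mu$ is $\pi_+\varepsilon$. So on cohomology $e(f)=\pi_+(\varepsilon\circ\pi^+f\circ\delta_0)$. If $f=\pi_+f'$, then $\varepsilon\circ\pi^+f\circ\delta_0=f'\circ\varepsilon\circ\delta_0=f'$. Hence $\pi_+$ is injective, and its image is the image of $e$.
\end{proof}

\section{Weight systems}\label{sec: weights}

\subsection{Definition and examples}

Let $Y$ be a smooth variety, and let $E_1,\ldots,E_m$ be overconvergent $F$-isocrystals on $Y$. Assume that, at each closed point, the slopes of each $E_j$ are non-negative and at most one of them is zero. A point is \emph{ordinary} if every $E_j$ has a slope zero there. The ordinary points form an open subset. At an ordinary closed point $y$, each $E_{j,y}$ contains a unique unit root line.

\begin{definition}
Let $S=\bigoplus_{\bn\in\N^m}S_\bn$ be the quotient of $\bigotimes_j\Sym(E_j^\vee)$ by a graded ideal whose graded pieces are overconvergent sub-$F$-isocrystals. Suppose that, at every ordinary closed point $y$, the ring $S_y$ is a domain and $\Spec S_y\subset\prod_jE_{j,y}$ contains the product of the unit root lines. Then the isocrystals $V_\bn=S_\bn^\vee$ are said to form a \emph{weight system}.
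\end{definition}

\begin{example}
\begin{enumerate}
\item The zero ideal gives $V_\bn=\bigotimes_j\Sym^{n_j}E_j$.
\item Let $Y$ be connected, and let $E$ be any overconvergent $F$-isocrystal on $Y$. Choose vertices $(a_j,b_j)$ of its generic Newton polygon. After a totally ramified extension of $K$, we can define $E_j$ to be $\bigwedge^{a_j}E$, with its Frobenius divided by a constant of valuation $b_j$. The slope condition holds by \S\ref{sec: slopes}(1).

Take for $S$ the multihomogeneous co-ordinate ring of the bundle of flags of type $(a_j)$ in $E$. At an ordinary point the unit root lines come from the slope filtration, which is such a flag. So we obtain a weight system. Up to a constant twist, $V_\bn$ is the Schur functor of $E$ with $n_j$ columns of length $a_j$.
\end{enumerate}
\end{example}

Weight systems are stable under pullback along morphisms of smooth varieties. Only finitely many slopes occur in the $E_j$. After a totally ramified extension of $K$, we may and do assume that \emph{every non-zero slope of every $E_j$ is at least $v(\varpi)$}.

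Let $w$ be the order of $(\cV/p^2)^\times$, and put $\bw=(w,\ldots,w)$. The \emph{weight space} $\cW$ is the disjoint union of copies of $\Sp R_0$ indexed by $\ba\in\{0,\ldots,w-1\}^m$. We identify $\bn=\ba+w\bz\in\N^m$ with the point $\bz$ of the copy indexed by $\ba$, and write $K(\bn)=K$ for its residue field.

\subsection{An attracting neighbourhood}

For the rest of \S\ref{sec: weights}, assume that $Y$ is finite \'etale over $\A^d$ and that all its points are ordinary. We use the notation of \S\ref{sec: cover}. Let $\widehat B$ be the $p$-adic completion of $B$, with unit ball $\widehat B^\circ$, and let a hat denote extension of scalars to $\widehat B$.

We view $S$ as a finitely generated graded $B$-algebra with connection. The inverse of its Frobenius structure is a horizontal isomorphism $\tau\colon S\to\sigma^*S$. For $\rho$ near $1$ these data descend to an algebra $S_\rho$ over $B_\rho$.

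Suppose given elements $h_j\in S$, of degree $w$ in the $j$th variable and degree $0$ in the others. Put $h=\prod h_j$, and let $S_{(h)}$ be the degree zero part of $S[1/h]$. It is generated as a $B$-algebra by the finite module $h^{-1}S_\bw$. Suppose further that $1,t_1,\ldots,t_r$ generate this module. For $\rho$ near $1$, the inequalities $|t_i|\leq1$ then define an affinoid domain $W_\rho$ in the analytification of $\Spec S_{\rho,(h)}$. Let $\sigma^*W_\rho$ be its base change along $\sigma$, and put
\[ u_j=\tau(h_j)/\sigma^*h_j\in\sigma^*S_{(h)}. \]

\begin{proposition}\label{prop: nbhd}
The $h_j$ and $t_i$ can be chosen so that, for all $\rho$ close enough to $1$:
\begin{enumerate}
\item over the Teichm\"uller lift of each closed point of $Y$, the point defined by the unit root lines lies in $W_\rho$;
\item on $\sigma^*W_\rho$ we have $|u_j-1|<|p|$ and $|\tau(t_i)|<1$.
\end{enumerate}
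\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $h$.} Let $L_j\subset\widehat E_j$ be the convergent unit root subobject, which has rank one. Restriction to the $L_j$ defines a map $\bigotimes_j\Sym(\widehat E_j^\vee)\to\bigoplus_\bn\bigotimes_jL_j^{-n_j}$. It kills the ideal defining $\widehat S$, because it is horizontal and does so at closed points. We obtain a surjection
\[ \mathrm{ev}\colon\widehat S\to\bigoplus_\bn\bigotimes_jL_j^{-n_j} \]
commuting with $\tau$.

The character attached to $L_j^{-w}$ is trivial modulo $p^2$. So $L_j^{-w}$ has a generator $\ell_j$ with $\tau(\ell_j)/\sigma^*\ell_j\in1+p^2\widehat B^\circ$. By density we can choose $h_j$ with $\mathrm{ev}(h_j)/\ell_j\in1+p^2\widehat B^\circ$. Then $\mathrm{ev}$ induces a map $\widehat S_{(h)}\to\widehat B$, whose kernel we call $J$, and
\[ u_j\in1+p^2\widehat B^\circ+\sigma^*J. \]

\emph{Step 2: a contracted lattice.} The map $\tau$ induces a map $J/J^2\to\sigma^*(J/J^2)$. The conormal module $J/J^2$ is a quotient of the dual of
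\[ G=\bigoplus_j\Hom(L_j,\widehat E_j/L_j), \]
and $\tau$ is induced by the transpose of the Frobenius $\Phi$ of $G$.

All slopes of $G$ are at least $v(\varpi)$. On each connected component, the norm of $\widehat B$ is the valuation at the generic point. The Dieudonn\'e--Manin theorem at the generic points therefore shows that the iterates of $\varpi^{-1}\Phi$ are uniformly bounded on $G$. Here a lattice means a finitely generated $\widehat B^\circ$-submodule spanning over $K$. Since $\widehat B^\circ$ is Noetherian, the images of any lattice under these iterates generate a lattice stable under $\varpi^{-1}\Phi$. Let $\Lambda\subset J/J^2$ be the image of its dual. As $\sigma$ is finite flat on $\widehat B^\circ$, we have $\tau(\Lambda)\subset\varpi\,\sigma^*\Lambda$.

\emph{Step 3: the choice of $t$ over $\widehat B$.} Write $H=h^{-1}\widehat S_\bw=\widehat B\oplus(H\cap J)$. The module $H\cap J$ surjects onto $J/J^2$. Choose generators $t_i$ of $H\cap J$ whose images generate $\Lambda$ over $\widehat B^\circ$. Put $y_i=\sigma^*t_i$ and $u=\prod u_j$. The element $u\,\tau(t_i)=\tau(ht_i)/\sigma^*h$ lies in $\sigma^*J$. By Steps 1 and 2 we can write
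\[ u\,\tau(t_i)=\sum_ld_{il}y_l+f_i(y),\qquad u_j=1+p^2b_j+g_j(y). \]
Here $d_{il}\in\varpi\widehat B^\circ$ and $b_j\in\widehat B^\circ$, while $f_i$ and $g_j$ are polynomials over $\widehat B$ vanishing at the origin to order at least $2$ and $1$ respectively.

Divide all the $t_i$ by the same large power of $\varpi$. This leaves the $d_{il}$ and $b_j$ unchanged, and makes the coefficients of $f_i$ and $g_j$ as small as we wish. We then have
\begin{equation}\label{eqn: ineq}
|u_j-1|\leq|p|^2,\qquad|\tau(t_i)|\leq|\varpi|\qquad\text{on }\{|y_1|,\ldots,|y_r|\leq1\}.
\end{equation}

\emph{Step 4: overconvergence.} The set $t_i+\varpi\widehat B^\circ+\sum_l\varpi\widehat B^\circ t_l$ is open in $H$, so it meets the dense submodule $h^{-1}S_\bw$. Replace $t_i$ by an element of the intersection. This changes neither the domain $\{|t|\leq1\}$ over $\widehat B$ nor the inequalities \eqref{eqn: ineq}. The elements $1,t_i$ still generate $H$, so they generate $h^{-1}S_\bw$ by faithful flatness of $B\to\widehat B$.

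Now (1) holds because $|\mathrm{ev}(t_i)|\leq|\varpi|$. The Berkovich spaces of the $\sigma^*W_\rho$ are compact, and as $\rho\to1$ they decrease to the domain in \eqref{eqn: ineq}. The conditions in (2) are open, so they hold for $\rho$ near $1$.
\end{proof}

\subsection{The universal root}\label{sec: universal}

Fix $\rho$ as in Proposition \ref{prop: nbhd}, and fix $\ba\in\{0,\ldots,w-1\}^m$. Put
\[ N^0=\cO(W_\rho)\otimes_{S_{\rho,(h)}}S_\rho[1/h]_\ba,\qquad N=(N^0\widehat\otimes_KR_0)\cdot h^z, \]
where $h^z$ is a formal symbol. The algebra $\cO(W_\rho)$ is the quotient of $B_\rho\langle t\rangle$ by the ideal of relations among the $t_i$. Hence the connection of $S$ extends to a bounded connection on $\cO(W_\rho)$ and on the finite module $N^0$.

By Proposition \ref{prop: nbhd}(2), $\tau$ defines a morphism $\sigma^*W_\rho\to W_\rho$ and a bounded map $\tau\colon N^0\to\sigma^*N^0$. For the same reason, $u^z=\exp(\sum_jz_j\log u_j)$ converges in $\cO(\sigma^*W_\rho)\widehat\otimes R_0$. Define
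\[ \nabla(fh^z)=\Big(\nabla f+f\sum_jz_j\frac{\nabla h_j}{h_j}\Big)h^z,\qquad\tau(fh^z)=u^z\,\tau(f)\,\sigma^*(h^z). \]

\begin{proposition}\label{prop: universal}
These formulas make $N$ a $B$-root over $R_0$. For $\bn=\ba+w\bz$ with $\bz\in\N^m$, the map
\[ S_{\rho,\bn}\to N_\bz,\qquad f\mapsto\big(f/\textstyle\prod_jh_j^{z_j}\big)\,h^z \]
is an injective morphism of $B$-roots. Moreover, there are constants $C_2$ and $\theta_0<1$, independent of $\bz$, such that for each $n\in N_\bz$ there is an $n'\in S_{\rho,\bn}$ with
\[ \|\tau(n-n')\|\leq C_2\,\theta_0^{\min\bz}\|n\|. \]
\end{proposition}

\begin{proof}
The connection is integrable because the forms $\nabla h_j/h_j$ are closed. The map $\tau$ is horizontal because $\nabla u^z=u^z\sum_jz_j\nabla u_j/u_j$. The same formulas show that the displayed map respects $\nabla$ and $\tau$.

Let $g_1,g_2,\ldots$ be a finite set of generators of $S_{\rho,\ba}$ over $A_\rho$. They generate $N^0$ over $A_\rho\langle t\rangle$, and we give $N^0$ the corresponding quotient norm. On $\sigma^*W_\rho$, the spectral norm of $x_i$ is at most $\rho^{1/q}<\rho$. The spectral norms of the $\tau(t_i)$ are less than some $\theta_0<1$. Hence $\|\tau(x^\alpha t^\beta g_i)\|/\rho^{|\alpha|}$ tends to zero as $|\alpha|+|\beta|\to\infty$. Surjections of $K$-Banach spaces split, so $\tau\colon N^0\to\sigma^*N^0$ is compact. Its twist by $u^z$ is then compact over $R_0$, and $N$ is a root.

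Suppose that $f\in S_{\rho,\bn}$ maps to zero, and let $y$ be the Teichm\"uller lift of a closed point. By Proposition \ref{prop: nbhd}(1), $f$ vanishes on the formal neighbourhood of a point of $\Spec S_{y,(h)}$. Since $S_y$ is a domain, $f$ vanishes in $S_y$. The Teichm\"uller points are Zariski dense in $\Sp B_\rho$, and $S_{\rho,\bn}$ is projective because it has a connection. So $f=0$.

Finally, write $n=\sum_{i,\beta}a_{i\beta}t^\beta g_i\,h^z$ with $a_{i\beta}\in A_\rho$ and $|a_{i\beta}|_\rho\leq2\|n\|$. Let $n'$ be the sum of the terms with $|\beta|\leq\min\bz$. It lies in the image of $S_{\rho,\bn}$, because $ht_i\in S_{\rho,\bw}$. Now $\|\tau(t^\beta)\|=O(\theta_0^{|\beta|})$, and the specialisations of $u^z$ are uniformly bounded. This gives the estimate.
\end{proof}

\section{Construction of the eigenvarieties}\label{sec: main}

\subsection{Reduction to a cover of affine space}

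The following lemma allows us to apply \S\ref{sec: weights} without passing to an open cover of $Y$.

\begin{lemma}\label{lemma: reduction}
Let $Y$ be a smooth connected variety. There are a finite \'etale cover $Y''$ of an affine space and a morphism $f\colon Y''\to Y$ such that every $F$-complex on $Y$ is isomorphic to $f_!$ of an $F$-complex on $Y''$.
\end{lemma}

\begin{proof}
By Jouanolou's trick there is a torsor $f'\colon Y'\to Y$ under a vector bundle, with $Y'$ affine. For such a map the counit $f'_!f'^!\to\mathrm{id}$ is an isomorphism.

Embed $Y'$ as a closed subvariety of $\A^d$, and choose a complement $\mathcal{E}\subset Y'\times\A^d$ to its tangent bundle. The addition map $\mathcal{E}\to\A^d$ is \'etale along the zero section. Since $\mathcal{E}$ is affine, there is a function on it which equals $1$ on the zero section and vanishes on the non-\'etale locus. Its non-vanishing locus $Y''$ is affine and \'etale over $\A^d$. By \cite[Proposition 5.2]{Ach17}, an affine variety in characteristic $p$ with an \'etale map to $\A^d$ also has a finite \'etale map to $\A^d$.

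Let $i\colon Y'\to Y''$ be the zero section, and let $f$ be the composite of the projection $Y''\to Y'$ with $f'$. Then $f_!(i_!f'^!\cM)\cong\cM$ for every $\cM$.
\end{proof}

\subsection{The main theorem}

\begin{setup}\label{setup}
Let $(V_\bn)$ be a weight system on a smooth variety $Y$. Let $g\colon X\to Y$ be a morphism of varieties, and let $\cM$ be an $F$-complex on $X$. We abbreviate $\cM\otimes g^+V_\bn$ to $\cM\otimes V_\bn$.
\end{setup}

\begin{theorem}\label{theo: main}
In Setup \ref{setup} there are constants $c>0$ and $b$, and coherent sheaves $\sH^i$ on $\cW\times\A^1$, almost all zero and supported on a Fredholm hypersurface, with the following property.

Let $s\in\Q$, and let $\Omega=\Sp R$ be a small enough connected affinoid neighbourhood of a given point of $\cW$. Then there is a bounded complex $C$ of finite projective $R$-modules, with an endomorphism $F$ which is a homotopy equivalence, such that:
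\begin{enumerate}
\item $\HH^i(C)$ is the module of sections of $\sH^i$ over $\Omega\times\{|T|\leq|q|^{-s}\}$, with $T$ acting as $F^{-1}$;
\item for all $\bn\in\N^m\cap\Omega$ with $s<c\min\bn-b$, and all $i$, there is a Frobenius-equivariant isomorphism
\[ \HH^i(C\otimes_RK(\bn))\cong\HH^i_c(X,\cM\otimes V_\bn)_{\leq s}. \]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: reductions.} By the projection formula we may replace $(X,\cM)$ by $(Y,g_!\cM)$. The isocrystal $V_\bn$ is a subobject of $\bigotimes_j\Sym^{n_j}E_j$. So on the non-ordinary locus $Z$ its slopes are at least $v(\varpi)\min\bn$. By Lemma \ref{lemma: slope}, for suitable $c$ and $b$ we have $\HH^*_c(Z,\cM\otimes V_\bn)_{\leq s}=0$ in the stated range. By localisation we may therefore assume that $Y$ is ordinary.

We treat the connected components of $Y$ separately. By Lemma \ref{lemma: reduction} and the projection formula, we may assume that there is a finite \'etale map $\pi\colon Y\to\A^d$. We also treat the components of $\cW$ separately, and fix the index $\ba$.

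\emph{Step 2: duality.} Put $\cM'=\cM(-d)[-d]$, and let $\cP$ represent $\pi_+\cM'$. By \S\ref{sec: hol}(2) and Proposition \ref{prop: idem}(2),
\begin{equation}\label{eqn: dual}
\HH^i_c(Y,\cM\otimes V_\bn)^\vee\cong\Hom(\cM',S_\bn[d-i])\cong e\,\HH^{-i}(C(S_{\rho,\bn})).
\end{equation}
Under this isomorphism the transpose of Frobenius corresponds to $U$.

\emph{Step 3: the complex.} Let $N$ be the root of \S\ref{sec: universal}, and let $(\Omega,s)$ be adapted to it. By Proposition \ref{prop: finite}, $C(N_R)_{\leq s}$ is a bounded complex of finite projective $R$-modules, on which $U$ is invertible.

The endomorphism $e$ commutes with $\chi(U)$ up to homotopy. Now $\chi(U)$ is zero on one summand of $C(N_R)$ and invertible on the other. So the components of $e$ between the two summands are null-homotopic. It follows that $e$ induces an idempotent of $C(N_R)_{\leq s}$ in the homotopy category, commuting with $U$. Idempotents of perfect complexes split. Let $C$ be the $R$-dual of the image of $e$, and let $F$ be the transpose of $U$.

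The modules $\HH^i(C)$ are killed by $\chi(F)$. Their formation commutes with shrinking $\Omega$, and decreasing $s$ replaces them by the corresponding direct summands. By \S\ref{sec: riesz} they glue to coherent sheaves on $\{\Delta=0\}$. This gives (1).

\emph{Step 4: control.} Let $\bn=\ba+w\bz$ lie in $\Omega$. By Proposition \ref{prop: finite},
\[ C(N_R)_{\leq s}\otimes_RK(\bn)=C(N_\bz)_{\leq s}. \]
By Propositions \ref{prop: control} and \ref{prop: universal}, the map $C(S_{\rho,\bn})_{\leq s}\to C(N_\bz)_{\leq s}$ is an isomorphism provided that
\[ C_1C_2\,\theta_0^{\min\bz}<|q|^s. \]
The constants here do not depend on $\Omega$, $s$ or $\bn$, and $\min\bz>\min\bn/w-1$. After adjusting $c$ and $b$, the inequality therefore holds whenever $s<c\min\bn-b$. Both identifications commute with $e$ and $U$ by naturality. Now (2) follows from \eqref{eqn: dual}.
\end{proof}

\section{Consequences for Frobenius eigenvalues}\label{sec: appl}

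We keep Setup \ref{setup}. We say that a slope $s$ is \emph{small} for $\bn$ if $s<c\min\bn-b$. When finitely many complexes are under consideration, we decrease $c$ and increase $b$ so that the same constants serve for all of them.

\subsection{Periodicity}

\begin{theorem}\label{theo: periodic}
Fix $s\in\Q$ and $\bn_0,\mathbf{d}\in\N^m$ with $\min\mathbf{d}>0$. Put
\[ H^i_n=\HH^i_c(X,\cM\otimes V_{\bn_0+n\mathbf{d}})_{\leq s}. \]
There is an integer $\nu\geq1$ such that the following hold for all $i$ and all large $n$.
\begin{enumerate}
\item On each residue class $n=r+\nu y$, the characteristic polynomial of Frobenius on $H^i_n$ is the value at $y$ of a fixed monic polynomial in $K\langle y\rangle[T]$.
\item The slopes of $H^i_n$ with their multiplicities, and the sizes of the Jordan blocks of Frobenius, depend only on $n$ modulo $\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
On a residue class $n=r+wy$, the map $y\mapsto\bn_0+n\mathbf{d}$ extends to an affine linear map from the closed unit disc to $\cW$. By compactness, $\Z_p$ is covered by finitely many discs of equal radius, each mapping into some $\Omega$ as in Theorem \ref{theo: main}. So for a suitable $\nu$, each class $n=r+\nu y$ has a perfect complex $C$ over $K\langle y\rangle$ whose fibre at $y$ computes $H^*_n$ for all large $y\in\N$.

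The ring $K\langle y\rangle$ is a principal ideal domain, and a non-zero element has finitely many zeros. Let $M^i$ be the free quotient of $\HH^i(C)$ by its torsion. For all but finitely many $y$, the $i$th cohomology of the fibre of $C$ is the fibre of $M^i$. This gives (1).

The Jordan type of $F$ on the fibres of $M^i$ is the generic one outside a finite set. Since $F$ is invertible on $M^i$, the constant term of its characteristic polynomial is a unit. So the Newton polygon of this polynomial is locally constant on $\Z_p$. Multiplying $\nu$ by a power of $p$ gives (2).
\end{proof}

\subsection{Limit $L$-functions}

A Fredholm series over $R_0$ is uniquely a convergent product of irreducible Fredholm series. These cut out the reduced irreducible components of its hypersurface \cite[\S4.2]{Con99}. On each component of $\cW$, define
\[ P_i=\prod_GG^{\,d_i(G)}, \]
where $G$ runs over the irreducible Fredholm series and $d_i(G)$ is the generic length of $\sH^i$ along $\{G=0\}$. This length is at most the multiplicity of $G$ in the series $\Delta$ used to construct $\sH^i$. So $P_i$ is a Fredholm series.

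Let $C$ and $R$ be as in Theorem \ref{theo: main}. Comparing divisors, we see that the factor of $P_i$ of slope $\leq s$ over $R$ is
\begin{equation}\label{eqn: generic}
P_{i,\leq s}=\det\big(1-TF\mid\HH^i(C)\otimes_R\Frac R\big).
\end{equation}

\begin{lemma}\label{lemma: classical}
A reciprocal zero of $P_i(\bn,T)$ whose slope is small for $\bn$ is an eigenvalue of Frobenius on $\HH^i_c(X,\cM\otimes V_\bn)$.
\end{lemma}

\begin{proof}
Let $s$ be the slope in question, and choose $C$ near $\bn$. Let $O$ be a discrete valuation ring of $\Frac R$ dominating the local ring at $\bn$, with residue field $K'$. By \eqref{eqn: generic}, $P_{i,\leq s}(\bn,T)$ is the determinant of $1-TF$ on the reduction of $\HH^i(C\otimes O)/\text{torsion}$. This reduction is a subquotient of $\HH^i(C\otimes K')$. Now apply Theorem \ref{theo: main}(2).
\end{proof}

By the trace formula, the $L$-function of an $F$-complex $\cN$ on $X$ is
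\[ L(X,\cN,T)=\prod_i\det\big(1-TF\mid\HH^i_c(X,\cN)\big)^{(-1)^{i+1}}. \]

\begin{theorem}\label{theo: L}
Let $\bn$ run through a sequence in $\N^m$ which converges to $\kappa\in\cW(K)$, and for which $\min\bn\to\infty$. Then, coefficient by coefficient,
\[ L(X,\cM\otimes V_\bn,T)\longrightarrow\prod_iP_i(\kappa,T)^{(-1)^{i+1}}. \]
\end{theorem}

\begin{proof}
Let $s$ be small for $\bn$, and choose $C$ near $\bn$. The alternating product of the polynomials $\det(1-TF\mid C^i)$ can be computed on cohomology, both over $\Frac R$ and at $\bn$. By \eqref{eqn: generic} and Theorem \ref{theo: main}(2), the functions $L(X,\cM\otimes V_\bn,T)$ and $\prod_iP_i(\bn,T)^{(-1)^{i+1}}$ therefore have the same reciprocal zeros and poles of slope $\leq s$.

Their quotient is a convergent product of factors $(1-\alpha T)^{\pm1}$ with $v(\alpha)>s$. So its coefficient of $T^r$ has valuation greater than $rs$, for each $r\geq1$. Along the sequence we can let $s$ tend to infinity.
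\end{proof}

For symmetric powers, with $\cM$ an isocrystal, the existence and meromorphy of the limit are due to Wan \cite{Wan00}. He expresses Dwork's unit root $L$-function as a finite product of powers of such limits. What Theorem \ref{theo: L} adds is the factorisation by cohomological degree.

\subsection{Weights}

Fix an embedding $\iota\colon\overline K\to\mathbb{C}$, and measure weights using $\iota$. We use the following results of Abe and Caro \cite[\S4]{AC18}. A mixed $F$-complex is an iterated extension of shifts of pure holonomic modules. The tensor product of a pure module with a pure isocrystal is pure. On a proper variety, the $i$th cohomology of a pure module of weight $\omega$ is pure of weight $\omega+i$.

\begin{theorem}\label{theo: weights}
Suppose that $X$ is projective, that $\cM$ is mixed, and that each $E_j$ is pure of weight $\omega_j$. Then $c$ and $b$ can be chosen so that the following holds. For each irreducible factor $G$ of $P_i$, on a component of $\cW$, there is a real number $\omega$ such that, for all $\bn$ in that component, every reciprocal zero of $G(\bn,T)$ of small slope has weight $\omega+\sum_jn_j\omega_j$.
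\end{theorem}

\begin{proof}
If $\cM$ is a pure module, this follows from Lemma \ref{lemma: classical}. In general, let $\cN$ run over the finitely many pure modules from which $\cM$ is built, and write $P_l^\cN$ for the associated series. It is enough to show that $G$ divides one of the $P_l^\cN$.

Since $G\neq1$, there is an $\bn_0$ such that $G(\bn_0,T)$ has a reciprocal zero, of slope $s$ say. Choose a neighbourhood $\Sp R$ of $\bn_0$ to which Theorem \ref{theo: main} applies, for $\cM$ and for all the $\cN$. The points $\bn\in\Sp R$ for which $s$ is small are Zariski dense. They remain so if we discard the proper closed subset on which the cohomology of the complexes attached to the $\cN$ fails to be locally free.

At each remaining point, a reciprocal zero of $G_{\leq s}(\bn,T)$ is an eigenvalue on $\HH^*_c(X,\cM\otimes V_\bn)$, by Lemma \ref{lemma: classical}. It is therefore an eigenvalue on some $\HH^l_c(X,\cN\otimes V_\bn)$, and so a reciprocal zero of $P^\cN_{l,\leq s}(\bn,T)$. Hence the resultant of $G_{\leq s}$ and $\prod_{\cN,l}P^\cN_{l,\leq s}$ vanishes identically. So $G$ and some $P_l^\cN$ have a common component over $\Sp R$. As $G$ is irreducible, it divides this $P_l^\cN$.
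\end{proof}

\subsection{Vanishing}

Let $X^\circ\subset X$ be the preimage of the ordinary locus of $Y$.

\begin{theorem}\label{theo: vanishing}
Suppose that $X$ is projective, that $X^\circ$ is affine, and that $\cM$ lies in the heart of the holonomic t-structure. Then $c$ and $b$ can be chosen so that $\HH^i_c(X,\cM\otimes V_\bn)$ has no small slopes for $i\neq0$. Consequently $P_i=1$ for $i\neq0$, and the limit in Theorem \ref{theo: L} is the reciprocal of the entire function $P_0(\kappa,T)$.
\end{theorem}

\begin{proof}
Let $a\colon Z\to X$ be the complement of $X^\circ$. By localisation and \S\ref{sec: hol}(4), the group $\HH^i(X,\cM\otimes V_\bn)$ injects into $\HH^i(Z,a^+\cM\otimes V_\bn)$ when $i<0$. It is a quotient of $\HH^i(Z,a^!\cM\otimes V_\bn)$ when $i>0$. The variety $Z$ is proper, and the slopes of $V_\bn$ on it are at least $v(\varpi)\min\bn$. So the first claim follows from Lemma \ref{lemma: slope}.

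If $P_i\neq1$, then $P_{i,\leq s}$ has positive degree near some $\bn_0$, for some $s$. Every neighbourhood of $\bn_0$ contains points $\bn$ for which $s$ is small. Lemma \ref{lemma: classical} then forces $i=0$.
\end{proof}

\begin{example}
Let $Y$ be a fine moduli space of principally polarised abelian varieties of dimension $r$, with level structure prime to $p$. Let $E$ be the $r$th exterior power of the first cohomology of the universal family, and $V_n=\Sym^nE$. The ordinary locus is the non-vanishing locus of the Hasse invariant, which is a section of an ample line bundle. So Theorem \ref{theo: vanishing} applies to every holonomic $F$-module on every projective variety finite over $Y$, whatever its singularities.
\end{example}

\end{document}
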